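\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\LL{{\mathcal L}}
\def\NN{{\mathcal N}}
\def\KK{{\mathcal K}}
\def\PP{{\mathcal P}}
\def\dist{\operatorname{dist}}

\begin{document}

\title[$L^3$ bounds for maximal averages along separated directions]{$L^3$ bounds for maximal averages along separated directions in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the maximal operator over line segments of all lengths, pointing in a $\delta$ separated set of directions, has norm $O(\delta^{-\epsilon})$ on the critical space $L^3(\R^3)$. Two incidence estimates reduce segments to tubes, and the recent Kakeya maximal theorem then applies. For $N$ directions which are $N^{-1/2}$ separated, this gives the optimal $L^p$ bound for every $p>1$, up to $N^\epsilon$.
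\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma\subset S^{d-1}$ consist of $N\ge2$ vectors. For $F:\R^d\to\R$ write
$$M_vF(x)=\sup_{r>0}\frac1{2r}\int_{-r}^r|F(x+tv)|dt,\qquad H_vF(x)=\mathrm{p.v.}\int F(x+tv)\frac{dt}t,$$
$$M^\Sigma F=\max_{v\in\Sigma}M_vF,\qquad H^\Sigma F=\max_{v\in\Sigma}|H_vF|.$$
Summing over the directions shows that both operators have $L^p$ norm $O(N^{1/p})$, for $1<p<\infty$. The norm of $M^\Sigma$ on $L^d$ is conjectured to be $O(N^\epsilon)$. This would imply the Kakeya maximal conjecture; see \cite[Section 5]{DP3}. In the plane, the sharp logarithmic bounds are due to Katz \cite{Ka1,Ka2}.

In $\R^3$, Demeter \cite{Dem} proved the $L^2$ bound $N^{1/4}$, up to logarithms, for segments of unit length. He treated both $N^{-1/2}$ separated and arbitrary directions. The logarithms were improved in \cite{DP1}. Segments of all lengths were handled in \cite{Ba,Kim} for equidistributed directions, and in \cite{DP2} for arbitrary ones. All these are $L^2$ results, and interpolation leaves a loss of $N^{1/6}$ on $L^3$.

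Demeter asked for optimal bounds at some $p>2$, in particular for the bound $N^\epsilon$ on $L^4$. He also asked whether the methods developed for tubes can be used for segments. We answer these questions for separated directions, at the critical exponent and for all lengths at once.

\begin{theorem}\label{main}
Assume $\|v-v'\|\ge\delta$ for all distinct $v,v'\in\Sigma\subset S^2$. Then for each $\epsilon>0$
$$\|M^\Sigma F\|_3\lesssim_\epsilon\delta^{-\epsilon}\|F\|_3.$$
\end{theorem}

The Nikodym maximal function $F^{**}_\rho(x)$ is the supremum of the averages of $|F|$ over the tubes of length $1$ and radius $\rho$ that contain $x$. Let $\NN(\rho)$ be the supremum of the $L^3(\R^3)$ norms of the operators $F\mapsto F^{**}_{\rho'}$, for $\rho\le\rho'\le1$. Theorem \ref{main} follows from the recent Kakeya maximal theorem \cite{O1} and the following comparison, whose proof does not use \cite{O1}.

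\begin{theorem}\label{compare}
For each $\epsilon>0$ there is $A$ such that, for $0<\delta<1$ and $\Sigma$ as in Theorem \ref{main},
$$\|M^\Sigma F\|_3\lesssim_\epsilon\delta^{-\epsilon}\NN(\delta^A)\|F\|_3.$$
\end{theorem}

\begin{corollary}\label{cor}
Assume the $N$ vectors in $\Sigma\subset S^2$ are $N^{-a}$ separated, for some fixed $a$. Then for $1<p<\infty$ and $\epsilon>0$
$$\|M^\Sigma F\|_p+\|H^\Sigma F\|_p\lesssim_{a,p,\epsilon}N^{\epsilon}\max\{1,N^{\frac3{2p}-\frac12}\}\|F\|_p.$$
\end{corollary}

The power of $N$ cannot be lowered. Take a maximal $N^{-1/2}$ separated set, and let $F$ be the indicator function of the unit ball. Then $M^\Sigma F(x)\gtrsim|x|^{-1}$ for $2\le|x|\le cN^{1/2}$. The conjecture for sets with no separation is not proved here; see Section \ref{final}.

The proof rests on the fact that, for separated directions, the loss on $L^2$ comes only from pieces which are affine images of tube averages. Everything else is bounded on $L^2$ by $\delta^{-\epsilon}$. To see this we represent directions by lines and frequencies by points in the projective plane, and we count incidences twice. The first count takes place in that plane. It is Sz\'ekely's proof \cite{Sz} of the Szemer\'edi--Trotter theorem \cite{ST}. The second takes place in physical space, and uses the high--low idea of Guth, Solomon and Wang \cite{GSW}. The two counts cancel each other exactly, up to logarithms. An induction on the number of lines, with boundedly many steps, then treats a single dyadic range of frequencies. The ranges are decoupled by a bootstrapping argument in the manner of Nagel, Stein and Wainger \cite{NSW}.

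\section{Relation with the Nikodym maximal function}\label{rel}

After the solution of the Kakeya set conjecture in $\R^3$ by Wang and Zahl \cite{WZ}, the preprint \cite[Theorem 1.1]{O1} proved that the Kakeya maximal operator for tubes of radius $\rho$ maps $L^3(\R^3)$ to $L^3(S^2)$ with norm $O_\epsilon(\rho^{-\epsilon})$. This also follows from the local smoothing theorem of \cite{O2}, for which see the exposition \cite{Wa}. By Tao's equivalence of the Kakeya and Nikodym maximal conjectures \cite{Tao},
\begin{equation}\label{nik}
\NN(\rho)\lesssim_\epsilon\rho^{-\epsilon}\quad\text{for each }\epsilon>0.
\end{equation}

It is easy to pass from segments to tubes. The difficulty in the opposite direction is pointed out in \cite{Dem,DP1}. Tube averages essentially ignore frequencies above $1/\rho$. The multiplier of a segment has no decay along $v^\perp$, and many of these planes may share a line.

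Write $x=(x',x_3)$, $\xi=(\xi',\xi_3)$ and $p(\xi)=\xi'/\xi_3\in\R^2$. For each line $\ell\subset\R^2$ fix a vector $v_\ell=(u,c)$ with $|u|=1$ and $\ell=\{p:u\cdot p+c=0\}$. Then
\begin{equation}\label{dist}
|\xi\cdot v_\ell|=|\xi_3|\dist(p(\xi),\ell).
\end{equation}
Call a collection $\LL$ of lines {\em transverse} if any two of them make an angle at least $\delta$. It then has at most $4/\delta$ elements. Two such lines that meet a disc of radius $r$ cross within $3r/\delta$ of its center. We will prove the following.

\begin{proposition}\label{lines}
For each $\epsilon>0$ there is $A$ such that for each transverse $\LL$
$$\|\max_{\ell\in\LL}M_{v_\ell}F\|_3\lesssim_\epsilon\delta^{-\epsilon}\NN(\delta^A)\|F\|_3.$$
\end{proposition}

Fix $0<\epsilon<1/10$. We may assume that $\delta$ is a power of $2$, small in terms of $\epsilon$. Put
$$W=\delta^{-\epsilon},\qquad\Gamma=\delta^{-\epsilon^2},\qquad J=\lceil8/\epsilon^2\rceil.$$
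Implicit constants may depend on $\epsilon$. The symbol $\lessapprox$ also allows a power of $\log(1/\delta)$.

Let $m$ be a smooth function supported in $1/2\le|y|\le2$. It will range over a fixed family with uniformly bounded derivatives of each order, and all estimates will be uniform over this family. For $s\in2^\Z$ let $\Delta_{\ell,s}$ have the multiplier $m(\xi\cdot v_\ell/s)$. Thus
$$\Delta_{\ell,s}F(x)=\int F(x+tv_\ell/s)\kappa(t)dt$$
for a Schwartz function $\kappa$. Define $T_\ell F=(\Delta_{\ell,s}F)_s$. We write $|\cdot|$ for the norm in $\ell^2$, so that $|T_\ell F|$ is a square function.

A {\em slab function} is a function in $L^2\cap L^3$ with spectrum in $1/2\le|\xi_3|\le2$. We denote by $*_3$ convolution in $x_3$, and we let
$$\nu_R(t)=R^{-1}(1+|t|/R)^{-10}.$$
Note that $\nu_a*\nu_b\sim\nu_b$ for $a\le b$.

For $\lambda\in2^\Z$, the change of variables $x\mapsto(\lambda x',x_3+p_0\cdot x')$ induces the map $p\mapsto(p-p_0)/\lambda$. It preserves slab functions, transversality and $*_3$, and it only shifts the index $s$. We may therefore translate and dyadically dilate the $p$ plane.

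\section{Sums over well separated discs}\label{core}

Let $\LL$ be transverse. Let $\sigma\le\delta$ be a power of $2$, and assume
$$1\le R\le1/\sigma,\qquad\delta^{O(1)}\le\rho\le\sigma^{4J+8}.$$
Consider at most $16\delta^{-2}$ discs $\Theta=B(p_\Theta,\rho)$, with $\sigma$ separated centers in $B(0,3)$. Write $\Theta\sim\ell$ if $\ell$ meets the doubled disc $2\Theta$.

For each such pair let $g_{\ell,\Theta}$ be an $\ell^2$ valued slab function with spectrum in $\{p(\xi)\in\Theta\}$. Define
$$w_\Theta(x)=\rho^2(1+\rho|x'|+|x_3+p_\Theta\cdot x'|)^{-10},$$
$$G_{\ell,\Theta}=(|g_{\ell,\Theta}|^2*w_\Theta)^{1/2},\qquad H_\Theta=\max_{\ell:\,\Theta\sim\ell}\big(G_{\ell,\Theta}^2*_3\nu_R\big).$$
Then $\|w_\Theta\|_1\sim1$, and $|g_{\ell,\Theta}|\lesssim G_{\ell,\Theta}$ because of the frequency localization.

\begin{proposition}\label{key}
There is a function $X$, independent of $\ell$, such that for all $\ell\in\LL$
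$$\Big|\sum_{\Theta\sim\ell}g_{\ell,\Theta}\Big|\lessapprox\max_{\Theta\sim\ell}G_{\ell,\Theta}+X,\qquad\|X\|_2^2\lessapprox\Gamma\sum_\Theta\|H_\Theta\|_1.$$
\end{proposition}

We need two incidence estimates.

\begin{lemma}\label{szt}
Fix $n$ of the discs, and let $K\ge2$. The number of lines of $\LL$ incident to at least $K$ of them is $O(n^2/K^3+n/K)$.
\end{lemma}

\begin{proof}
The doubled discs are disjoint. Since $\rho/\sigma\ll\delta$, any two of them have at most one common line. Enlarging them slightly, we may assume that no line is tangent to them, and that no two lines cross on their boundaries.

Let $b$ be the number of lines in question. Join the centers of consecutive discs along each of these lines, following the line between the discs and radii inside them. This draws a simple graph with $n$ vertices, at least $bK/2$ edges and at most $b^2$ crossings. By the crossing lemma (see \cite{Sz}), either $bK\lesssim n$ or $(bK)^3/n^2\lesssim b^2$.
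\end{proof}

\begin{lemma}\label{planar}
Let $\alpha_1,\ldots,\alpha_K\in[-3,3]$ be $\tau$ separated, with $\tau\le1$. Let $r\ge1$ be a power of $2$ and $L=1+\log_2r$. Let each $S_i\subset\R$ be a union of dyadic unit intervals, with density at most $\beta$ in every dyadic interval of length $r$. Put
$$\mu(a,y)=\#\{i:y+\alpha_ia\in S_i\}.$$
If $k\ge2$ and $k>100LK\beta$, then $\{\mu\ge k\}$ has density $O(L^4K^2\beta^2k^{-3})$ in every square of side at least $Kr/\tau$.
\end{lemma}

Counting pairs of strips would only give $k^{-2}$. The extra factor $k^{-1}$ is essential, and we obtain it in Section \ref{two}.

\begin{proof}[Proof of Proposition \ref{key}]
For $1\le j\le J+1$ put $r_j=\sigma^{-4j}$ and $H_{\Theta,j}=H_\Theta*_3\nu_{r_j}$. We have $R\le r_1$, $r_{J+1}/\sigma\le1/\rho$ and
\begin{equation}\label{avg}
G_{\ell,\Theta}^2*_3\nu_{r_j}\lesssim H_{\Theta,j},\qquad H_{\Theta,1}*_3\nu_{r_j}\sim H_{\Theta,j}.
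\end{equation}
We will often use the following consequence of the shape of $w_\Theta$. Let $|y'|\lesssim1/\rho$. Translation by $y$ changes $G_{\ell,\Theta}$ by a bounded factor if $|y_3+p_\Theta\cdot y'|\lesssim1$. It changes $H_{\Theta,j}$ by a bounded factor if $|y_3+p_\Theta\cdot y'|\lesssim r_j$. In particular, $H_{\Theta,j}$ is essentially constant on cubes of side $r_j$.

Tile $\R^3$ by dyadic cubes $q$ of side $r_1$, with centers $x_q$. The {\em type} of $(q,\Theta)$ is the least $j\in\{1,\ldots,J\}$ such that
$$H_{\Theta,j}(x_q)\le\Gamma H_{\Theta,j+1}(x_q).$$
The type is $0$ if there is no such $j$. On each $q$ we split the sum over $\Theta$ according to type.

\medskip
\noindent{\em Step 1: type $0$.}
Let $E_\Theta$ be the union of the cubes of type $0$ for $\Theta$. On this set $H_{\Theta,1}\gtrsim\Gamma^JH_{\Theta,J+1}>0$.

Given $\Theta'\ne\Theta$, let $y'=(p_{\Theta'}-p_\Theta)/|p_{\Theta'}-p_\Theta|^2$ and $y=(y',-p_\Theta\cdot y')$. Then $|y'|\le1/\sigma$ and $y_3+p_{\Theta'}\cdot y'=1$. On a segment $\{x+ty:|t|\le r_{J+1}\}$, both $G_{\ell,\Theta}$ and $H_{\Theta',J+1}$ are essentially constant, while
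$$H_{\Theta',1}(x+ty)\sim H_{\Theta',1}(x+te_3).$$
By \eqref{avg} and Chebyshev's inequality, $E_{\Theta'}$ has density $O(\Gamma^{-J})$ on the segment. Since $\Gamma^{-J}\le\delta^8$, it follows that
$$\int_{E_{\Theta'}}G_{\ell,\Theta}^2\lesssim\delta^8\|H_\Theta\|_1.$$
Now
$$\sum_{\Theta\sim\ell}G_{\ell,\Theta}1_{E_\Theta}\le\max_{\Theta\sim\ell}G_{\ell,\Theta}+\sum_{\Theta\sim\ell}\sum_{\Theta'\ne\Theta}G_{\ell,\Theta}1_{E_{\Theta'}}.$$
There are $O(\delta^{-1})$ lines and $O(\delta^{-2})$ discs. By Cauchy--Schwarz, the squared $L^2$ norms of the double sums add up over $\ell$ to $O(\delta\sum_\Theta\|H_\Theta\|_1)$. This part can be put in $X$.

\medskip
\noindent{\em Step 2: equalizing the weights.}
Fix a type $j\ge1$ and a dyadic cube $q^*$ of side $r_{j+1}$, with center $x^*$. Let
$$S=\Gamma\sum_\Theta H_{\Theta,j+1}(x^*).$$
We may assume $S>0$. Round $\Gamma H_{\Theta,j+1}(x^*)+\delta^2S$ up to a power of $2$, called $\eta_\Theta$. These numbers take $\lessapprox1$ values, and their sum is $O(S)$.

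Fix one value $\eta$, taken by $n$ discs. Until the end of the proof we consider only these discs. Let $K_\ell$ be the number of them incident to $\ell$. Let $q_\Theta^*$ be the union of the cubes $q\subset q^*$ of type $j$ for $\Theta$. By construction and \eqref{avg},
\begin{equation}\label{weights}
H_{\Theta,j}\lesssim\eta\ \text{ on }q_\Theta^*,\qquad\int_{q^*}H_{\Theta,1}\lesssim\eta|q^*|.
\end{equation}
Put $U_\ell=|\sum_{\Theta\sim\ell}g_{\ell,\Theta}1_{q^*_\Theta}|$ and $\theta=\sqrt{n\eta}$. We will show that on $q^*$
\begin{equation}\label{goal}
U_\ell\lessapprox\max_{\Theta\sim\ell}G_{\ell,\Theta}+\theta+V_\ell,\qquad\sum_\ell\int_{q^*}V_\ell^2\lessapprox n\eta|q^*|.
\end{equation}
This suffices. Indeed, we add up the functions $\theta+(\sum_\ell V_\ell^2)^{1/2}$ over $\eta$ and $j$, and note that $n\eta\lesssim S$ and $\sum_{q^*}S|q^*|\lesssim\Gamma\sum_\Theta\|H_\Theta\|_1$.

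Lines with $K_\ell\le1$ satisfy \eqref{goal} with $V_\ell=0$. For the others, Lemma \ref{szt} and a dyadic summation give
\begin{equation}\label{count}
\sum_{K_\ell>\sqrt n}K_\ell\lessapprox n,\qquad\sum_{2\le K_\ell\le\sqrt n}K_\ell^3\lessapprox n^2.
\end{equation}

\medskip
\noindent{\em Step 3: the lines with $K_\ell>\sqrt n$.}
Let $\varphi_q$ be a Schwartz function adapted to $q$, with $|\varphi_q|\ge1$ on $q$ and spectrum in $B(0,1/r_1)$. The spectra of the functions $g_{\ell,\Theta}$, $\Theta\sim\ell$, are $c\sigma$ separated, because $|\xi_3|\ge1/2$ there. Thus the products $g_{\ell,\Theta}\varphi_q$ are orthogonal.

For arbitrary $y$ we have
$$G_{\ell,\Theta}^2(x+y)\lesssim(1+\rho|y'|)^{10}G_{\ell,\Theta}^2(x+(y_3+p_\Theta\cdot y')e_3).$$
Using this and \eqref{avg}, we find
$$\int_qU_\ell^2\lesssim\sum_{\Theta\sim\ell}\int G_{\ell,\Theta}^2|\varphi_q|^2\lesssim|q|\sum_{\Theta\sim\ell}H_{\Theta,1}(x_q).$$
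By \eqref{weights}, $\int_{q^*}U_\ell^2\lesssim K_\ell\eta|q^*|$. In view of \eqref{count} we may take $V_\ell=U_\ell$.

\medskip
\noindent{\em Step 4: the lines with $2\le K_\ell\le\sqrt n$.}
Here we use $U_\ell\lesssim\sum_{\Theta\sim\ell}G_{\ell,\Theta}1_{q^*_\Theta}$. The terms not exceeding $2\sqrt\eta$ add up to at most $2\theta$. Also, $G_{\ell,\Theta}^2\lesssim r_j\eta$ on $q^*_\Theta$, by \eqref{avg} and \eqref{weights}. So there remain $\lessapprox1$ dyadic heights $h\ge\sqrt\eta$. Let
$$\mu_h(x)=\#\{\Theta\sim\ell:x\in q^*_\Theta,\ h\le G_{\ell,\Theta}(x)<2h\}.$$
If $\mu_h\le1$, then $h\mu_h\le\max_{\Theta\sim\ell}G_{\ell,\Theta}$. Hence the first inequality in \eqref{goal} holds with
$$V_\ell=\sum_{h,k}hk\,1_{\{\mu_h\ge k\}}.$$
The sum is over dyadic $h$ as above and dyadic $2\le k\le K_\ell$ with $hk>C_1L\theta$. Here $L=1+\log_2r_j$, and $C_1$ is a large constant.

Let $e$ be a unit vector parallel to $\ell$. The numbers $\alpha_\Theta=p_\Theta\cdot e$, $\Theta\sim\ell$, are $\sigma/2$ separated. In particular $K_\ell\lesssim1/\sigma$. Slice $q^*$ by the planes parallel to $(e,0)$ and $e_3$, with coordinates $a=x'\cdot e$ and $x_3$. On a slice, $G_{\ell,\Theta}$ is essentially a function of $x_3+\alpha_\Theta a$.

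Let $S_\Theta$ be the union of the dyadic unit intervals that contain the value of $x_3+\alpha_\Theta a$ at some point of the slice lying in $q^*_\Theta\cap\{G_{\ell,\Theta}\ge h\}$. Suppose that a dyadic interval of length $r_j$ contains $b\ge1$ of them, and let $x$ be one of the corresponding points. On the vertical line through $x$ we have $G_{\ell,\Theta}\gtrsim h$ on $b$ unit intervals, all within distance $r_j$ of $x$. Thus
$$bh^2/r_j\lesssim G_{\ell,\Theta}^2*_3\nu_{r_j}(x)\lesssim\eta.$$
This is the density hypothesis of Lemma \ref{planar}, with $r=r_j$ and $\beta=C\eta/h^2$. The other hypotheses hold as well, since $r_{j+1}\ge2K_\ell r_j/\sigma$ and
$$k>C_1L\theta/h\ge C_1LK_\ell\eta/h^2.$$
Applying the lemma on each slice gives
$$h^2k^2|\{\mu_h\ge k\}|\lessapprox\frac{K_\ell^2\eta^2k}{(hk)^2}|q^*|\le\frac{K_\ell^3\eta^2}{\theta^2}|q^*|=\frac{K_\ell^3\eta}n|q^*|.$$
The second estimate in \eqref{count} now finishes the proof of \eqref{goal}.
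\end{proof}

\section{The square function restricted to a slab}\label{slab}

The next result is the main step. Its first part says that averaging in the vertical variable removes the loss on $L^2$. This is what makes the induction close.

\begin{proposition}\label{ind}
There are $R\le\delta^{-O(1)}$ and $B\lesssim W^4$ with the following properties. For each transverse $\LL$ and each slab function $F$,
\begin{equation}\label{a}
\big\|\max_{\ell\in\LL}(|T_\ell F|^2*_3\nu_R)^{1/2}\big\|_2\le B\|F\|_2.
\end{equation}
Moreover, there are functions $X,Y\ge0$ such that
\begin{equation}\label{b}
\max_{\ell\in\LL}|T_\ell F|\le X+Y,\quad\|X\|_2\le B\|F\|_2,\quad\|Y\|_3\le B\,\NN(\delta^2/R)\|F\|_3.
\end{equation}
\end{proposition}

We prove by induction on $i\ge0$ that \eqref{a} and \eqref{b} hold for collections with at most $W^{3+i}$ lines. The constants $R_i\in2^\Z$ and $B_i$ will satisfy
\begin{equation}\label{rec}
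\delta^{-2}\le R_i\le R_{i+1}\le R_i^{O(1)},\qquad B_{i+1}\lessapprox\Gamma B_i+W.
\end{equation}
For $i=0$, Plancherel's theorem allows $R_0=\delta^{-2}$, $B_0\sim W^{3/2}$ and $Y=0$. All transverse collections are covered when $i=\lceil1/\epsilon\rceil$, and \eqref{rec} then gives $B_i\lesssim W^4$.

Assume the statement for $i$, and let $n=W^{4+i}$. Put
$$\sigma_1=1/R_i,\qquad\sigma_{j+1}=\sigma_j^{4J+10}\quad(1\le j\le J),\qquad\Lambda=R_{i+1}=1/\sigma_{J+1}.$$
Since \eqref{a} persists, up to a constant, when $R$ increases, we may assume $n/W<\#\LL\le n$. Note that any term bounded pointwise by a function with $L^2$ norm $\lessapprox(\Gamma B_i+W)\|F\|_2$ is acceptable in both \eqref{a} and \eqref{b}.

\subsection{The heavy points}

Call $\LL'\subset\LL$ {\em heavy} if $\#\LL'>n/W$. For each heavy set fix a smallest closed disc, possibly a point, that meets all its lines. Go through the heavy sets in order of increasing radius. Select a set if it shares at most one line with each set selected before. Let $Z\ne\emptyset$ consist of the centers of the selected discs.

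We have $\#Z\le2W$. Otherwise $b=\lceil2W\rceil$ selected sets would cover at least $bn/W-b^2/2>n$ lines.

If the lines meeting $B(p,r)$ form a heavy set, then two of them also meet a selected disc of radius at most $r$. So $\dist(p,Z)\le6r/\delta$. We conclude that
\begin{equation}\label{light}
B(p,r)\text{ meets at most }n/W\text{ lines if }r<\delta\dist(p,Z)/6.
\end{equation}

For each $\ell$ let $z_\ell$ be a point of $Z$ nearest to $\ell$, and let $d_\ell=\dist(z_\ell,\ell)$. Say that $p$ is {\em radial} for $\ell$ if
$$\dist(p,\ell)+d_\ell<\delta|p-z_\ell|/10.$$
In this case $\ell$ makes an angle less than $\delta/2$ with $p-z_\ell$. So each $p$ is radial for at most $\#Z$ lines.

Suppose that each $\Delta_{\ell,s}$ is composed with a uniformly bounded multiplier, in such a way that only frequencies radial for $\ell$ remain. By Plancherel's theorem, the $\ell^2$ sum over $\ell$ and $s$ then has $L^2$ norm $O(W^{1/2}\|F\|_2)$. Such terms are acceptable.

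We treat separately the entries of $T_\ell F$ with $s\ge d_\ell/\Lambda$ and those with $s<d_\ell/\Lambda$.

\subsection{The short segments}

Let $s\ge d_\ell/\Lambda$. At the cost of a factor $2W$ we consider only the lines with a given $z_\ell$, which we translate to $0$. Then $v_\ell=(u,c)$ with $|c|=d_\ell$.

Let $\Phi_r$ have the multiplier $\phi(\xi'/r)$, where $\phi$ is a smooth bump with $1_{B(0,1)}\le\phi\le1_{B(0,2)}$. Put $\Lambda'=\Lambda\delta^{-2}$ and split
$$F=(1-\Phi_{\Lambda's})F+\Phi_{s/100}F+F_s.$$
By \eqref{dist}, the frequencies of the first term that survive $\Delta_{\ell,s}$ are radial for $\ell$.

The function $\Delta_{\ell,s}\Phi_{s/100}F$ vanishes unless $|c|\sim s$, which leaves $O(1)$ values of $s$. Let $M'$ and $M_3$ be the Hardy--Littlewood maximal operators in $x'$ and $x_3$. Since
$$|\Phi_{s/100}F(x'+tu/s,y)|\lesssim(1+|t|)^3M'F(x',y),$$
the second term contributes $O(M_3M'F)$. This is acceptable.

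The multipliers defining the $F_s$ have overlap $\lessapprox1$, and their kernels are bounded in $L^1$. By interpolation,
\begin{equation}\label{ann}
\sum_s\|F_s\|_p^p\lessapprox\|F\|_p^p,\qquad p=2,3.
\end{equation}
Let $R\ge1$ and $h_s=(|F_s|^2*_3\nu_R)^{1/2}$. If $d_\ell\le Rs$, Minkowski's inequality gives
$$(|\Delta_{\ell,s}F_s|^2*_3\nu_R)^{1/2}(x)\lesssim\int|\kappa(t)|(1+|t|)^5h_s(x'+tu/s,x_3)dt.$$
Only planar averages appear on the right. In the plane, the maximal average along $N$ directions at a fixed scale has $L^2$ norm $O(\sqrt{\log N})$, by \cite{Ka1}. Using this for each $s$ and $x_3$, and then \eqref{ann}, we get
\begin{equation}\label{plane}
\Big\|\max_\ell\Big(\sum_{s\ge d_\ell/R}|\Delta_{\ell,s}F_s|^2*_3\nu_R\Big)^{1/2}\Big\|_2\lessapprox\|F\|_2.
\end{equation}
With $R=\Lambda$, this is the estimate needed for \eqref{a}. Slab functions satisfy $|g|^2\lesssim|g|^2*_3\nu_1$. So \eqref{plane} with $R=1$ takes care of the scales $s\ge d_\ell$ in \eqref{b}.

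For each $\ell$ there remain $\lessapprox1$ scales $d_\ell/\Lambda\le s<d_\ell$. Their contribution to \eqref{b} is $\lessapprox\sup_sY_s$, where
$$Y_s=\max_{\ell:\,d_\ell\le\Lambda s}|\Delta_{\ell,s}F_s|.$$
Fix $s$ and use the variables $(sx',x_3/\Lambda)$. Now $F_s$ has spectrum in $B(0,C\Lambda')$, and the vectors $v_\ell/s$ have length comparable to $1$. Therefore
$$|\Delta_{\ell,s}F_s(x)|\lesssim\sum_{k\ge0}2^{-k}\frac1{|\mathbf T_k|}\int_{\mathbf T_k}|F_s|,$$
where $\mathbf T_k$ is a tube centered at $x$, of length $2^k$ and radius $2^k/\Lambda'$. By dilation invariance, $\|Y_s\|_3\lesssim\NN(1/\Lambda')\|F_s\|_3$. Thus \eqref{ann} gives
$$\|\sup_sY_s\|_3\lessapprox\NN(\delta^2/\Lambda)\|F\|_3.$$
This is the only place where tubes are used.

\subsection{The long segments}

For $d_\ell>0$, let $T_\ell'$ consist of the entries of $T_\ell$ with $s<d_\ell/\Lambda$. Assign $\ell$ to the dyadic square $Q\ni z_\ell$ whose side $l(Q)$ lies in $[\delta^{-2}d_\ell,2\delta^{-2}d_\ell)$. Let $\LL_Q$ be the set of lines assigned to $Q$, and consider only those $Q$ for which it is nonempty.

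By \eqref{dist}, $T'_\ell$ sees only frequencies with
\begin{equation}\label{strip}
\dist(p,\ell)\le4\delta^2l(Q)/\Lambda.
\end{equation}
Such a point $p$ is radial for $\ell$ if $p\notin3Q$. If $p\in3Q$, it belongs to
$$\Omega_Q=\{p\in5Q:\dist(p,Z)\ge\delta^2l(Q)/4\}.$$
Since $\dist(p,Z)\le5l(Q)$ on $5Q$, the sets $\Omega_Q$ have overlap $\lessapprox1$.

Fix $Q$, and normalize it to be a unit square contained in $[-1/2,1/2]^2$. Let $\PP$ be the set of the crossing points of $\LL_Q$ that lie in $4Q$. There are at most $16\delta^{-2}<\Gamma^J$ of them, and they are at distance at least $\delta^2/2$ from $Z$. We cover $\PP$ by few families of well separated discs.

Let $n_j(p)=\#(\PP\cap B(p,3\sigma_j))$. For each $p\in\PP$ there is $j\le J$ with $n_j(p)\le\Gamma n_{j+1}(p)$. Among the points with a given $j$, choose a maximal subset whose mutual distances exceed $7\sigma_{j+1}$. Order it by decreasing $n_{j+1}$.

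Each chosen point $p$ has fewer than $\Gamma$ predecessors within distance $\sigma_j$. Indeed, the discs of radius $3\sigma_{j+1}$ around $p$ and around these predecessors are disjoint and lie in $B(p,3\sigma_j)$, and each contains at least $n_{j+1}(p)$ points of $\PP$. Greedy coloring therefore splits the chosen points into $O(\Gamma)$ classes, each $\sigma_j$ separated.

Center a disc $\Theta$ of radius $20\sigma_{j+1}$ at each chosen point. Altogether we obtain $O(\Gamma)$ families, and each satisfies the hypotheses of Section \ref{core} with $R=R_i$. The discs have bounded overlap and lie in $\Omega_Q$. By \eqref{light}, each is incident to at most $n/W$ lines. The concentric discs $\frac12\Theta$ cover the $1/\Lambda$ neighborhood of $\PP$.

Let $0\le\phi_\Theta\le1$ be a smooth bump supported in $\Theta$ and equal to $1$ on $\frac12\Theta$. Order the discs by decreasing radius, and put
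$$\omega_\Theta=\phi_\Theta\prod_{\Theta'<\Theta}(1-\phi_{\Theta'}),\qquad\widehat{F_\Theta}(\xi)=\omega_\Theta(p(\xi))\widehat F(\xi).$$
Only $O(1)$ factors are nontrivial on $\Theta$, so $\omega_\Theta$ is again a bump adapted to $\Theta$. After multiplication by a smooth cutoff to the slab, these multipliers have kernels bounded in $L^1$. Interpolation between $L^2$ and $L^\infty$ gives
\begin{equation}\label{orth}
\sum_Q\sum_\Theta\|F_\Theta\|_p^p\lessapprox\|F\|_p^p,\qquad p=2,3.
\end{equation}

If $p\in3Q$ satisfies \eqref{strip} for two lines of $\LL_Q$, then it is within $1/\Lambda$ of $\PP$, and so $\sum_\Theta\omega_\Theta(p)=1$. Hence, for $\ell\in\LL_Q$, every frequency of $T'_\ell(F-\sum_\Theta F_\Theta)$ is either radial for $\ell$, or lies in $\Omega_Q$ and is seen by no other line of $\LL_Q$. By Plancherel's theorem these terms are acceptable.

It remains to estimate $\sum_\Theta T_\ell'F_\Theta$. By \eqref{strip}, only the discs $\Theta\sim\ell$ contribute. We apply Proposition \ref{key} to each family, with the lines $\LL_Q$ and $g_{\ell,\Theta}=T'_\ell F_\Theta$.

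Note that $G_{\ell,\Theta}^2\le|T_\ell F_\Theta|^2*w_\Theta$, and that the induction hypothesis applies to $F_\Theta$ and the lines incident to $\Theta$. Its first part \eqref{a} gives
\begin{equation}\label{H}
\|H_\Theta\|_1\lesssim B_i^2\|F_\Theta\|_2^2.
\end{equation}
Return to the original coordinates, keeping $\|w_\Theta\|_1\sim1$. Sum over the $O(\Gamma)$ families, take an $\ell^2$ sum over $Q$, and use \eqref{orth}. We find a single function $X$ such that
$$\Big|\sum_\Theta T'_\ell F_\Theta\Big|\lessapprox\Gamma\max_{\Theta\sim\ell}G_{\ell,\Theta}+X,\qquad\|X\|_2\lessapprox\Gamma B_i\|F\|_2.$$

For \eqref{a}, we have
$$\big(\max_{\Theta\sim\ell}G_{\ell,\Theta}^2\big)*_3\nu_\Lambda\lesssim\sum_Q\sum_\Theta H_\Theta*_3\nu_\Lambda.$$
The integral of the right side is $\lessapprox B_i^2\|F\|_2^2$, by \eqref{H} and \eqref{orth}.

For \eqref{b}, let $X_\Theta,Y_\Theta$ be provided by the induction hypothesis. Then
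$$\max_{\Theta\sim\ell}G_{\ell,\Theta}\le\Big(\sum_Q\sum_\Theta X_\Theta^2*w_\Theta\Big)^{1/2}+\Big(\sum_Q\sum_\Theta(Y_\Theta^2*w_\Theta)^{3/2}\Big)^{1/3}.$$
By \eqref{orth}, the first term has $L^2$ norm $\lessapprox B_i\|F\|_2$. The second has $L^3$ norm $\lessapprox B_i\NN(\delta^2/R_i)\|F\|_3$. This proves \eqref{rec}, and with it Proposition \ref{ind}. \qed

\section{The decoupling of the slabs}\label{dec}

Let $M$ be the Hardy--Littlewood maximal operator on $\R$. Let $S_m$ be the square function on $\R$ with multipliers $m(y/s)$, $s\in2^\Z$. Put $q=3+2/\epsilon$, so that $W^{3-q}=\delta^2$.

The next lemma provides pointwise inequalities, up to errors which can be summed over the directions. This way of using good-$\lambda$ inequalities goes back to \cite{Dem,DD}.

\begin{lemma}\label{oned}
(i) There is a fixed probability measure $\pi$, on a bounded family of functions $m$ as in Section \ref{rel}, such that for $0\le g\in L^3(\R)$
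$$Mg\lesssim W\Big(\int(S_mg)^2d\pi(m)\Big)^{1/2}+e,\qquad\|e\|_3^3\lesssim\delta\|g\|_3^3.$$
(ii) Let $g=(\sum_k|g_k|^{3/2})^{2/3}\in L^3(\R)$ and $G=(\sum_k(S_mg_k)^{3/2})^{2/3}$. Then
$$G\le WMg+e,\qquad\|e\|_3^3\lesssim\delta\|g\|_3^3.$$
The same holds if $G$ is the modulus of the Hilbert transform of $g\in L^3(\R)$.
\end{lemma}

\begin{proof}
(i) Consider the Poisson extension of $g$. Let $g^*$ be its nontangential maximal function with aperture $1$, and let $Ag$ be its Lusin area function with aperture $2$. Murai and Uchiyama \cite{MU} proved that, for large $W$ and all $\lambda>0$,
$$|\{g^*>W\lambda,\ Ag\le\lambda\}|\le C\exp(-cW)|\{g^*>\lambda\}|.$$
Take $e=g^*1_{\{g^*>2WAg\}}$. The set $\{W\lambda<e\le2W\lambda\}$ is contained in the set on the left, so
$$\|e\|_3^3\lesssim W^3\exp(-cW)\|g^*\|_3^3\lesssim\delta\|g\|_3^3.$$
Moreover, $Mg\lesssim g^*\le2WAg+e$.

It remains to bound $Ag$. Up to a constant, $(Ag)^2$ is an average of the squares of the dyadic square functions with multipliers
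$$\psi(y)=ay\exp(-a|y|+itay)\quad\text{or}\quad\psi(y)=a|y|\exp(-a|y|+itay),$$
where $1\le a\le2$ and $|t|\le2$. A dyadic partition of unity gives $\psi(y)=\sum_{l\in\Z}2^{-|l|}m_l(2^{-l}y)$, with $m_l$ in a bounded family. By Cauchy--Schwarz, $(S_\psi g)^2\lesssim\sum_l2^{-|l|}(S_{m_l}g)^2$. This defines $\pi$.

(ii) We use standard weighted theory, for which see \cite{GR}. The function $(Mg)^{(q-3)/(q-1)}$ is an $A_1$ weight, so $(Mg)^{3-q}$ is an $A_q$ weight. Its constant depends only on $q$. The weighted vector valued inequalities for singular integrals give
$$\int G^q(Mg)^{3-q}\lesssim\int|g|^q(Mg)^{3-q}\le\int|g|^3.$$
Hence $e=G1_{\{G>WMg\}}$ satisfies $\|e\|_3^3\lesssim W^{3-q}\|g\|_3^3$.
\end{proof}

Let $P_k$ have the multiplier $\chi(2^{-k}\xi_3)$. Here $\chi$ is smooth, real, supported in $1/2\le|y|\le2$, and $\sum_kP_k^2=1$. Fix a transverse $\LL$. Let $\KK$ be the $L^3$ norm of $\max_\ell M_{v_\ell}$, which is finite. Let $\KK_1$ be the supremum over $m$ of the $L^3$ norms of $F\mapsto\max_\ell|T_\ell P_0F|$.

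\begin{proposition}\label{boot}
We have $\KK\lesssim W^5\KK_1+1$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{oned}(i) to $F\ge0$ on the lines parallel to each $v_\ell$. The errors can be summed, since $\#\LL\le4/\delta$. Minkowski's inequality then gives
$$\|\max_\ell M_{v_\ell}F\|_3\lesssim W\sup_m\|\max_\ell|T_\ell F|\|_3+\|F\|_3.$$
The maximum over $\ell$ and the $\ell^q$ norm differ by a factor of at most $(\#\LL)^{1/q}\lesssim W$. So the Littlewood--Paley inequality in $x_3$, with values in $\ell^q(\ell^2)$, gives
$$\|\max_\ell|T_\ell F|\|_3\lesssim W\Big\|\max_\ell\Big(\sum_k|T_\ell P_k^2F|^2\Big)^{1/2}\Big\|_3.$$

Let $C_r$ be the best constant in
$$\Big\|\max_\ell\Big(\sum_k|T_\ell P_kF_k|^r\Big)^{1/r}\Big\|_3\le C_r\Big\|\Big(\sum_k|F_k|^r\Big)^{1/r}\Big\|_3.$$
By dilation invariance, $C_3\le\KK_1$. Lemma \ref{oned}(ii), applied along each $v_\ell$ to the functions $P_kF_k$, and the Fefferman--Stein inequality in $x_3$ show that $C_{3/2}\lesssim W\KK$. The underlying operator is linear, so complex interpolation gives $C_2\lesssim(W\KK\KK_1)^{1/2}$.

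Take $F_k=P_kF$ and use the Littlewood--Paley inequality once more. We get
$$\KK\lesssim W^2(W\KK\KK_1)^{1/2}+1,$$
and the claim follows.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{compare}}

\begin{proof}[Proof of Proposition \ref{lines}]
Let $\mathcal SF=\max_\ell|T_\ell P_0F|$ and $N=\#\LL$. With $R$ as in Proposition \ref{ind}, put $D=W^4\NN(\delta^2/R)$. By \eqref{b},
\begin{equation}\label{weak}
|\{\mathcal SF>\lambda\}|\lesssim D^3\big(\lambda^{-2}\|F\|_2^2+\lambda^{-3}\|F\|_3^3\big).
\end{equation}
We also have the trivial bounds $\|\mathcal SF\|_p^p\lesssim N\|F\|_p^p$, for $p=2$ and $p=q$.

Given $\lambda$, split $F$ according to whether
$$|F|>N\lambda,\qquad\lambda/W<|F|\le N\lambda,\qquad\text{or}\qquad|F|\le\lambda/W.$$
Use the trivial $L^2$ bound for the first part, \eqref{weak} for the second, and the trivial $L^q$ bound for the third. Integration against $\lambda^2d\lambda$ gives
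$$\|\mathcal SF\|_3^3\lesssim\big(1+D^3(W+\log(NW))+NW^{3-q}\big)\|F\|_3^3.$$
Thus $\KK_1\lesssim WD$. By Proposition \ref{boot}, $\KK\lesssim\delta^{-10\epsilon}\NN(\delta^2/R)$. Since $R\le\delta^{-O(1)}$ and $\epsilon$ is arbitrary, we are done.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{compare}]
Split $\Sigma$ into $O(1)$ parts of diameter at most $1$, and consider one of them. It has $O(\delta^{-2})$ elements, and $|v\times v'|\gtrsim\delta$ for $v\ne v'$.

For each pair, the unit vectors $e$ with $|\det(v,v',e)|\le c\delta^5$ form a set of measure $O(c\delta^4)$. If $c$ is small, some $e$ avoids all these sets. Rotate so that $e=e_3$. The horizontal projections of the directions are then nonzero, and make angles $\gtrsim\delta^5$ with each other.

The operator $M_v$ does not depend on the length of $v$. So Theorem \ref{compare} follows from Proposition \ref{lines}, with $c\delta^5$ in place of $\delta$. Combining it with \eqref{nik} gives Theorem \ref{main}.
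\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Theorem \ref{main} gives the bound $N^\epsilon$ for $M^\Sigma$ on $L^3$. Lemma \ref{oned}(ii), with $\delta=1/N$, transfers it to $H^\Sigma$. This is the comparison used in \cite{DD,DP2}. Now interpolate with the trivial bound $N^{1/p}$, taking $p$ either close to $1$ or very large.
\end{proof}

\section{A two dimensional result}\label{two}

We now prove Lemma \ref{planar}. Let $Q$ be a square of side $r'\ge Kr/\tau$, and assume $k\le K$ and $\beta>0$.

For $i\ne j$ and intervals $I,I'$, consider the parallelogram
$$\Pi=\{(a,y):y+\alpha_ia\in I,\ y+\alpha_ja\in I'\}.$$
Its diameter is $O(r/\tau)$ if $|I|,|I'|\le r$. On $\Pi$, the two linear forms are independent and uniformly distributed. Tiling the plane by such parallelograms, we find
$$|\{\mu\ge2\}\cap Q|\lesssim K^2\beta^2|Q|.$$
This settles the case $k<6L$.

Assume $k'=k/L\ge6$, and let $\gamma=100K\beta/k'$. Then $\beta<\gamma<1$. Let $\mathcal I_i$ consist of the maximal dyadic intervals in which $S_i$ has density greater than $\gamma$. They cover $S_i$, and $S_i$ has density at most $2\gamma$ in each of them. Their lengths lie in $[1,r)$. Their union has density at most $\beta/\gamma$ in every dyadic interval of length $r$.

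For each dyadic length $w$ put
$$f_{i,w}=\sum_{I\in\mathcal I_i,\,|I|=w}1_{3I},\qquad\mu_w(a,y)=\sum_if_{i,w}(y+\alpha_ia).$$
Let $Q'$ be the dilate of $Q$ by a large constant. We claim that
\begin{equation}\label{high}
\int_{Q'\cap\{\mu_w\ge k'/4\}}\mu_w^2\lesssim k'|Q|.
\end{equation}

We have $0\le f_{i,w}\le3$, and its mean on each dyadic interval of length $r$ is at most $9\beta/\gamma$. Subtract these means, and call the result $o_i(y+\alpha_ia)$. The subtracted quantities add up to at most $9K\beta/\gamma\le k'/8$. So $\mu_w\le2\sum_io_i$ on the domain in \eqref{high}.

Next, $\int_{Q'}o_i^2\lesssim(\beta/\gamma)|Q|$. For $i\ne j$, the integral of $o_io_j$ vanishes on each parallelogram $\Pi$ formed by two dyadic intervals of length $r$, and the mean of $|o_io_j|$ there is $O(\beta^2/\gamma^2)$. The parallelograms meeting the boundary of $Q'$ have total area $O(r'r/\tau)=O(|Q|/K)$. Hence
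$$\int_{Q'}\Big(\sum_io_i\Big)^2\lesssim\Big(\frac{K\beta}\gamma+\frac{K\beta^2}{\gamma^2}\Big)|Q|\lesssim k'|Q|,$$
which proves \eqref{high}.

Now let $(a,y)\in Q$ satisfy $\mu(a,y)\ge k$. For some $w$, there are at least $k'$ indices $i$ such that $y+\alpha_ia$ lies both in $S_i$ and in an interval $I_i\in\mathcal I_i$ of length $w$. Order them by the size of $\alpha_i$, and split them into three consecutive groups, each with at least $k'/4$ elements.

Take $i$ in the first group and $j$ in the third. Let $\Pi$ be the parallelogram formed by $I_i$ and $I_j$. For $l$ in the middle group, the form $y+\alpha_la$ is a convex combination of the forms with indices $i$ and $j$. It therefore stays in $3I_l$ throughout $\Pi$. Thus
$$\Pi\subset Q'\cap\{\mu_w\ge k'/4\}.$$

Let $\mathcal F_w$ be the family of all parallelograms obtained in this way, each labeled by its pair $(i,j)$. Every point of $Q\cap\{\mu\ge k\}$ belongs, for some $w$, to at least $(k'/4)^2$ of the sets
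$$\Pi\cap\{y+\alpha_ia\in S_i,\ y+\alpha_ja\in S_j\},\qquad\Pi\in\mathcal F_w.$$
Each of these has area at most $4\gamma^2|\Pi|$. Also, $\sum_{\Pi\in\mathcal F_w}1_\Pi\le\mu_w^2$. By \eqref{high},
$$(k')^2|Q\cap\{\mu\ge k\}|\lesssim\gamma^2\sum_w\sum_{\Pi\in\mathcal F_w}|\Pi|\lesssim\gamma^2Lk'|Q|.$$
Since $\gamma^2L/k'\sim L^4K^2\beta^2k^{-3}$, the lemma follows. \qed

\section{Final remarks}\label{final}

Proposition \ref{lines} is more general than Theorem \ref{compare}. It applies to the directions $(\cos\alpha_j,\sin\alpha_j,c_j)$, where the $\alpha_j$ are $\delta$ separated modulo $\pi$ and the $c_j$ are arbitrary real numbers.

The bound $N^\epsilon$ on $L^3(\R^3)$ for $N$ arbitrary directions remains open. Our argument relies on the principle that two small, distant discs have at most one common line. This is used in Lemma \ref{szt} and in the count of the radial frequencies. It fails for Cantor type sets, in which a bounded number of clusters appears at each of $\log N$ widely separated scales. Treating one such scale at a time would lose a constant at each step, and hence a power of $N$.

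It would also be interesting to know whether the loss $\delta^{-\epsilon}$ in Theorem \ref{compare} can be replaced by a power of $\log(1/\delta)$, and whether the comparison holds on $L^d(\R^d)$ for $d\ge4$.

\end{document}
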